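# The multiplicative coalescent, the Wilson–Fisher fixed point, and the ε-expansion for hierarchical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Long-range percolation on the $d$-dimensional hierarchical lattice, with interaction $\|x-y\|^{-d-\alpha}$, has upper critical dimension $3\alpha$. For $d<3\alpha$, Hutchcroft conjectured that the rescaled critical cluster sizes in a large block converge to a non-zero fixed point of a renormalization map built from the multiplicative coalescent. We prove this when $\varepsilon=3\alpha/d-1$ is positive and small, for every $d\ge1$ and every block side $L\ge2$, including the dyadic lattice. The convergence is exponentially fast and the limit is universal. We also show that the susceptibility diverges as a power, whose exponent has an asymptotic expansion to all orders in $\varepsilon$, beginning $1+\frac34\varepsilon$.

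The proof compares laws through smooth test functions of the cluster sizes. One renormalization step contracts their high derivatives. This reduces the map, up to a small Lipschitz error, to an explicit polynomial map in finitely many moments.

## 1. Introduction and results

In high dimensions, large critical percolation clusters merge essentially as in the Erdős–Rényi graph, whose critical window is described by Aldous's multiplicative coalescent [3]. Below the upper critical dimension, this description is expected to fail. Following Wilson and Fisher [19], physicists predict that a new fixed point of the renormalization group branches off the mean-field one and governs the critical behaviour.

For hierarchical spin systems, this picture has been rigorous since the work of Bleher and Sinai [4]. For hierarchical percolation, Hutchcroft [13] wrote down the exact renormalization map. The expected picture below the upper critical dimension is as follows.

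(a) The critical orbit converges to a non-zero fixed point [13, Conjecture 7.1]. The existence of such a fixed point is [13, Problem 7.3].

(b) The susceptibility exponent exists and has an expansion in the distance to the upper critical dimension.

**Contributions of this paper:**

(i) **Scaling limit.** We prove (a) in an interval below the upper critical dimension, for the standard model on every hierarchical lattice. The block side need not be large, and the model need not be spread out.

(ii) **Universality and exponents.** In the same interval, the limit is the same for a large class of microscopic models, and (b) holds to all orders.

(iii) **Proof techniques.** We give a norm in which the renormalization map acts as a finite-dimensional map plus a contraction. No spin representation is used.

We do not prove (a) for all $\alpha\in(d/3,d)$; see Section 8.

**Organization of the paper:** The results are stated in Section 1.3. Section 2 collects definitions and the results that we quote. Section 3 discusses related work and outlines the argument. Sections 4–7 contain the proofs, and Section 8 lists open problems.

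**Notation:** For $x=(x_i)$ with $x_i\ge0$, put $\sigma_k(x)=\sum_i x_i^k$. Concatenation of vectors is written $x\sqcup x'$, and $\ell^s_\downarrow$ is the set of non-negative non-increasing sequences in $\ell^s$. We use throughout
$$N=L^d,\quad \varepsilon=\frac{3\alpha}d-1,\quad \lambda=L^\alpha,\quad \kappa=(N\lambda)^{-1/2},\quad \rho=\kappa\lambda,\quad u_*=\lambda-1,\quad w_*=\frac{u_*}\lambda .$$
Thus $N\rho^2=\lambda$ and $N\rho^3=N^{\varepsilon/2}$. We always take $0\le\varepsilon\le 1/14$, small enough that $\kappa(2\lambda-1)$ is bounded away from $1$ from below it. This is possible because that quantity equals $1-(1-1/\lambda)^2$ at $\varepsilon=0$. Note that $N\rho^4<1$. Constants $c,C$ do not depend on $\varepsilon$ unless written $C_\varepsilon$.

### 1.1. Model formulation

The hierarchical lattice is $\bigoplus_{i\ge1}(\mathbb Z/L\mathbb Z)^d$. An *$n$-block* is a set of points that agree in all coordinates after the $n$th. It consists of $N$ blocks of level $n-1$.

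For every $n\ge1$ and every $n$-block, join each pair of its points independently with probability $1-\exp(-\beta L^{-(d+\alpha)n})$. The union of these edges is long-range percolation with kernel proportional to $\|x-y\|^{-d-\alpha}$. For $0<\alpha<d$, its critical point $\beta_c$ is positive and finite [7, 15]. Write $\chi(\beta)$ for the expected size of the cluster of the origin.

Now keep only the edges of levels at most $n$. Let $K_n$ be the cluster of the origin. Let $X_n^\beta$ be the decreasing list of cluster sizes in the $n$-block of the origin, multiplied by $\sqrt\beta\,\kappa^n$.

Given masses $x$, join $i$ and $j$ independently with probability $1-e^{-tx_ix_j}$. The vector $\mathrm{MC}_t(x)$ of component masses is the multiplicative coalescent at time $t$. Put $\mathrm{MC}=\mathrm{MC}_1$, and define
$$\mathcal R\mu=\text{law of }\ \mathrm{MC}\big(\kappa(X^1\sqcup\dots\sqcup X^N)\big),\qquad X^1,\dots,X^N\ \text{i.i.d. with law }\mu .$$
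The law $\mu_n^\beta$ of $X^\beta_n$ satisfies $\mu^\beta_{n+1}=\mathcal R\mu_n^\beta$. Moreover,
$$u_n(\beta):=\mathbb E\sigma_2(X_n^\beta)=\beta\lambda^{-n}\,\mathbb E_\beta|K_n|. \tag{1.1}$$

### 1.2. Motivation and known results

Hutchcroft determined the order of the critical two-point function [12], and of the moments and tails of critical cluster volumes in all three regimes [13]. For $d\ge3\alpha$, the rescaled clusters $X_n^{\beta_c}$ vanish in the limit. For $d<3\alpha$, they are tight and do not vanish. Tightness gives subsequential limits, but it gives neither convergence nor a fixed point of $\mathcal R$.

### 1.3. Our results

Fix $d\ge1$ and $L\ge2$. There is $\varepsilon_0=\varepsilon_0(N)>0$ such that the following three theorems hold for $0<\varepsilon\le\varepsilon_0$.

**Theorem 1.1 (Scaling limit).** *There is a probability measure $\mu_*$ on $\ell^2_\downarrow\setminus\{0\}$, with $\mathcal R\mu_*=\mu_*$, such that $X_n^{\beta_c}$ converges in distribution to $\mu_*$ in $\ell^s_\downarrow$ for every $s>2d/(d+\alpha)$. Further:*

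*(a) For every polynomial $Q$ in $\sigma_2,\sigma_3,\dots$, we have $|\mathbb EQ(X_n^{\beta_c})-\mu_*(Q)|\le C_{Q,\varepsilon}N^{-\varepsilon n/2}$.*

*(b) Define $G>0$ by $G^2=\dfrac{u_*^3\log N}{4(1-1/N)}\,\varepsilon$. Under $\mu_*$, as $\varepsilon\downarrow0$,*
$$\mathbb E\sigma_2=u_*+O(\varepsilon),\qquad \mathbb E\sigma_3=G+O(\varepsilon),\qquad \operatorname{Var}\sigma_2=2G^2/u_*+O(\varepsilon^{3/2}).$$

In particular, for each $j\ge1$, the ratio $\mathbb E_{\beta_c}|K_n|^j/L^{(\alpha+(j-1)(d+\alpha)/2)n}$ converges to a positive constant.

**Theorem 1.2 (Universality).** *There is $\eta_0=\eta_0(N)>0$ with the following property. Let $Z$ list the component sizes of any finite random graph with independent edges, and suppose that $(\mathbb E\sigma_3(Z))^2\le\eta_0(\mathbb E\sigma_2(Z))^3$. Then, for some $t>0$, the iterates under $\mathcal R$ of the law of $tZ$ converge to $\mu_*$ in $\ell^2_\downarrow$.*

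**Theorem 1.3 (The ε-expansion).** *There is $\gamma=\gamma(\varepsilon)$ such that $\chi(\beta)\asymp(\beta_c-\beta)^{-\gamma}$ as $\beta\uparrow\beta_c$. There are numbers $\gamma_k=\gamma_k(N)$ such that, for every $j\ge1$,*
$$\gamma=1+\tfrac34\varepsilon+\sum_{k=2}^j\gamma_k\varepsilon^k+O(\varepsilon^{j+1})\qquad\text{as }\varepsilon\downarrow0 .$$

## 2. Definitions and quoted results

### 2.1. Vectors and laws

Apart from the limit, all vectors are finite. The order of the coordinates is ignored, as are zero coordinates. Put
$$s_q(x)=\sum_ix_i^2e^{qx_i},\qquad F(w)=\frac w{1-w}.$$
Then $F(w_*)=u_*$ and $F'(w_*)=\lambda^2$.

A *percolation law* is the law of a constant multiple of the component sizes of a finite graph with independent edges. Such laws are finitely supported, and $\mathcal R$ preserves them. An *orbit* is a sequence of percolation laws with $\mu_{n+1}=\mathcal R\mu_n$.

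Let $e^\delta_u$ consist of $\lfloor u/\delta^2\rfloor$ coordinates equal to $\delta$. We think of its limit as $\delta\to0$ as *dust* of strength $u$. The distance of $x$ from this dust is measured by
$$\omega_u(x)=|\sigma_2(x)-u|+\|x\|_\infty .$$

### 2.2. Test functions and moments

Let $\mathcal C$ be the class of functions $\Phi$ of finite vectors that are smooth on each $[0,\infty)^n$ and satisfy $\partial_i\Phi=0$ whenever $x_i=0$. Write $|\nabla^j\Phi|(x)$ for the largest absolute value of a partial derivative of order $j$. Derivatives in appended zero coordinates are included. Set
$$P\Phi(x)=\mathbb E\Phi(\mathrm{MC}(x)),\qquad \mathcal G\Phi(x)=\sum_{i<j}x_ix_j\big(\Phi(x^{ij})-\Phi(x)\big),$$
where $x^{ij}$ is $x$ with coordinates $i$ and $j$ merged.

A *polynomial* means a polynomial in $\sigma_2,\sigma_3,\dots$, where $\sigma_k$ has degree $k$. The generator $\mathcal G$ maps polynomials to polynomials, and raises the degree of a homogeneous one by two.

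Put $y_2=\sigma_2-u_*$ and $y_k=\sigma_k$ for $k\ge3$. For a multiset $\pi$ of integers at least $2$, let $|\pi|$ be its sum and let $y_\pi=\prod_{k\in\pi}y_k$. For a large integer $M$, chosen in Section 5, define
$$\mathbf m(\mu)=\big(\mu(y_\pi)\big)_{2\le|\pi|\le M}.$$
A percolation law is *$r$-small* if all these moments are at most $r$ in absolute value.

### 2.3. Quoted results

**(Q1) Universal tightness** [11, Section 2]. In a finite graph with independent edges, let $n_*$ be the least integer such that the largest component has size at least $n_*$ with probability at most $1/e$. Then the component $K$ of any given vertex satisfies $\mathbb P(|K|\ge sn_*)\le e^{1-s/9}\,\mathbb P(|K|\ge n_*)$ for all $s\ge1$.

**(Q2)** [13, Section 1]. If $\varepsilon=0$, then $\mathbb E_{\beta_c}|K_n|\asymp\lambda^n$ and $\mathbb E_{\beta_c}|K_n|^2\asymp n^{-1/2}\lambda^{3n}$.

**(Q3)** [13, Section 1]. If $d/3<\alpha<d$, then $(X_n^{\beta_c})$ is tight in $\ell^s_\downarrow\setminus\{0\}$ for every $s>2d/(d+\alpha)$.

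**(Q4)** [3]. The multiplicative coalescent is a Feller process on $\ell^2_\downarrow$.

**(Q5) Sharpness** [1, 8]. We have $\chi(\beta)<\infty$ for $\beta<\beta_c$.

## 3. Discussion

### 3.1. Related work

The closest work is [13]. From it we take the map $\mathcal R$, the results (Q2) and (Q3), and the use of differential equations for the moments of the $\sigma_k$. The leading-order relations between cumulants in Section 6.1 also underlie its computation of logarithmic corrections at $d=3\alpha$.

Euclidean counterparts of the estimates in [13] are proved in [14]. Metric scaling limits of Erdős–Rényi type for hierarchical models are studied in [5]. For non-rigorous expansions in long-range percolation, see [17].

Non-Gaussian fixed points of hierarchical spin systems were constructed in [4, 6, 10]. We borrow from that literature the separation of small and large fields. Testing a distributional recursion against smooth functions is the idea of the contraction method [18]. The contraction estimate in Proposition 5.4 is of Lasota–Yorke type [16], and Lemma 5.2 uses Lindeberg's replacement argument.

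### 3.2. Overview of the proof

At $\varepsilon=0$, the critical orbit converges to dust of strength $u_*$. Near this dust, the moment of $y_\pi$ is multiplied by about $N\rho^{|\pi|}$ in each step. So there is one expanding direction and one nearly neutral direction. A cubic term in the neutral direction creates the new fixed point.

Two difficulties arise. The moment equations do not close. Also, a rare block can make the coalescent supercritical, so that its power series cannot be summed.

Section 4 handles rare blocks through the total mass that must be deleted to make a vector close to dust. This quantity contracts under $\mathcal R$. Section 5 shows that each derivative of a test function gains a factor $\kappa(2\lambda-1)<1$. Taking enough derivatives therefore beats the number $N$ of sub-blocks, even when $N=2$. Sections 6 and 7 analyse the resulting finite-dimensional map.

## 4. Proofs: A priori estimates

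### 4.1. Four lemmas

The first lemma is a standard inequality of tree-graph type [2].

**Lemma 4.1.** *Let $X$ list the component masses of a finite graph with independent edges and positive vertex masses. For non-decreasing functions $\psi,\psi_l\ge0$,*
$$\mathbb E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\ \prod_lX_{i_l}\psi_l(X_{i_l})\le\prod_l\mathbb E\sum_iX_i\psi_l(X_i),$$
$$\mathbb E\prod_i\big(1+X_i\psi(X_i)\big)\le\exp\Big(\mathbb E\sum_iX_i\psi(X_i)\Big).$$

**Proof:** Write each factor $X_{i_l}$ as a sum over the vertices of that component. Given the components of some vertices, the rest of the graph is percolation on the remaining vertices, where components are stochastically smaller. This gives the first inequality. The second follows by expanding the product. ∎

In particular, $\operatorname{Var}\sigma_k\le\mathbb E\sigma_{2k}$, and each moment of $\sigma_k$ is bounded by a polynomial in the numbers $\mathbb E\sigma_j$.

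**Lemma 4.2.** *Let $X$ have a percolation law $\mu$. Let $u,v$ be the means of $\sigma_2,\sigma_3$ under $\mu$, and let $u',v'$ be their means under $\mathcal R\mu$.*

*(a) $\mathbb E\sum_iX_i^3\exp(cX_i/v^{1/3})\le Cv$. Hence $\mathbb E\sigma_k\le C_kv^{k/3}$ for $k\ge3$.*

*(b) $1/u'\ge\lambda/u-1$.*

*(c) If $v\to0$ while $u,u'$ stay in a compact subset of $(0,\infty)$, then*
$$1/u'=\lambda/u-1+o(1),\qquad v'=(1+o(1))N^{\varepsilon/2}(u'/u)^3v.$$

**Proof:** Let $b$ be $n_*$ times the vertex mass. Since $n_*\ge2$, Markov's inequality gives $b\le2(ev)^{1/3}$. Summing (Q1) over vertices yields
$$\mathbb E\sum_i X_i1\{X_i\ge sb\}\le e^{1-s/9}\,v/b^2\qquad(s\ge1),$$
and (a) follows.

Run the coalescent that defines $\mathcal R\mu$ for $t\in[0,1]$. All intermediate laws are percolation laws. The means start from $u/\lambda$ and $N\kappa^3v$, and satisfy
$$\dot u=\mathbb E[\sigma_2^2-\sigma_4],\qquad \dot v=3\,\mathbb E[\sigma_2\sigma_3-\sigma_5].$$
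Lemma 4.1 gives $\dot u\le u^2$, which proves (b), and also $\dot v\le3uv$. By (a) and the bound $|\operatorname{Cov}(\sigma_2,\sigma_3)|^2\le\mathbb E\sigma_4\,\mathbb E\sigma_6$,
$$\dot u=u^2+O(v^{4/3}),\qquad \dot v=3uv+O(v^{5/3}).$$
Integration gives (c). ∎

**Lemma 4.3.** *Suppose that $s_q(z)\le w<1$, and let $Y=\mathrm{MC}(z)$.*

*(a) $\mathbb Es_{(1-w)q}(Y)\le F(w)$.*

*(b) If $w$ is bounded away from $1$ and $q$ is large, then with probability at least $1-\exp(-q^{1/4})$,*
$$\|Y\|_\infty\le q^{-1/2}\qquad\text{and}\qquad|\sigma_2(Y)-F(\sigma_2(z))|\le q^{-1/4}.$$

**Proof:** Consider the branching process in which type $i$ has a Poisson$(z_iz_k)$ number of children of type $k$. The mass of the component of $i$ is dominated by the total mass $T_i$ of this process started from $i$. Put $q'=(1-w)q$. Induction on the number of generations, using $e^a-1\le ae^a$, gives
$$\mathbb Ee^{q'T_i}\le e^{z_i(q'+qw)}=e^{qz_i},\qquad \mathbb E\,T_ie^{q'T_i}\le z_ie^{qz_i}\big(1+F(w)\big).$$
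Multiplying the second bound by $z_i$ and summing proves (a). Hence $\mathbb P(\|Y\|_\infty>q^{-1/2})\le Cqe^{-c\sqrt q}$.

Stop the coalescent when a mass exceeds $q^{-1/2}$ or $\sigma_2$ exceeds $F(w)+1$. Until then, $\sigma_2$ has drift $\sigma_2^2-\sigma_4=\sigma_2^2+O(1/q)$. Its jumps are at most $2/q$, and its predictable quadratic variation grows at rate at most $2\sigma_3^2=O(1/q)$. By Freedman's inequality [9], the martingale part stays below $q^{-1/3}$ in absolute value, except with probability $2\exp(-cq^{1/3})$. Gronwall's inequality now gives (b). ∎

**Lemma 4.4 (Trimming).** *Let $X$ be as in Lemma 4.1. Suppose that $\mathbb Es_{q+\theta}(X)\le T-\iota$, where $\theta\ge1$ and $0<\iota\le1$. Let $\tau$ be the least total mass of a set of coordinates whose deletion leaves $s_q\le T$. Then $\mathbb Ee^{\theta\tau/2}\le C_T\,\theta\,\iota^{-1/2}$.*

**Proof:** Put $f_t(x)=x\min(1,txe^{qx})$ and $Z_t=\sum_if_t(X_i)-tT$. If $s_q(X)>T$, list the coordinates in increasing order. Let $b$ be the one at which the partial sums of $X_i^2e^{qX_i}$ first exceed $T$. For $t=e^{-qb}/b$, the sum of the later coordinates is at most $Z_t$. Thus, in all cases,
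$$\tau\le\|X\|_\infty+\sup_{t\ge0}Z_t.$$

The function $(e^{\theta f_t(x)}-1)/x$ is non-decreasing, and $e^{\theta f_t(x)}-1\le\theta tx^2e^{(q+\theta)x}$. Lemma 4.1 therefore gives $\mathbb Ee^{\theta Z_t}\le e^{-\theta t\iota}$. Rounding $\theta t$ up to a positive integer and summing, we get
$$\mathbb Ee^{\theta\sup_tZ_t}\le e^T/\iota.$$
Also $\mathbb Ee^{\theta\|X\|_\infty}\le e+\theta^2T$. The Cauchy–Schwarz inequality completes the proof. ∎

### 4.2. The defect of a vector

Fix a small *level* $r>0$, and put
$$q=r^{-1/4},\qquad h=r^{1/400},\qquad k(r)=\big\lceil\tfrac1{16}\log_N(1/r)\big\rceil .$$
In the rest of this section and in Section 5, $o(1)$ refers to $r\to0$ unless stated otherwise. For $0\le a\le2h$, define the *defect*
$$D_a(x)=\min\Big\{\sum_{i\in I}x_i+\big(u_*-\sigma_2(x_{I^c})\big)_+\ :\ s_q(x_{I^c})\le u_*+a\Big\}.$$
For a minimizing $I$, we call the coordinates in $I$ *deleted* and the others *kept*. Kept coordinates are at most $q^{-1/2}$. Hence, with $D=D_a(x)$,
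$$\sigma_2(x)\le u_*+2h+D^2,\qquad \omega_{u_*}(x)\le3h+2D+D^2. \tag{4.1}$$
Redistributing mass among a bounded number of coordinates increases $D_a$ by $O(q^{-1/2})$, since we may delete all of those coordinates.

Call a percolation law *regular* at level $r$ if it is $r$-small and $\mathbb E\exp(D_{h^2}(X)/h^{3/2})\le2$.

**Proposition 4.5.** *If $r$ is small and $\mu_{n-k(r)},\dots,\mu_n$ are $r$-small members of an orbit, then $\mu_n$ is regular.*

**Proof:** Put $k=k(r)$. By Lemma 4.2(a), each of these laws has
$$\mathbb Es_{2q}\le u_*+Cr^{3/4}\le u_*+h^2/2.$$
Apply Lemma 4.4 with $T=u_*+h^2$ and $\theta=q$. The trimming cost satisfies $\mathbb Ee^{q\tau/2}\le r^{-C}$. So $\tau\le q^{-1/2}$ except with probability $\exp(-q^{1/4})$.

Deleting inputs can only lower $\sigma_2$ of the output of the coalescent. Apply Lemma 4.3(b) to the trimmed inputs, and use the convexity of $F$. In one step of the recursion, except with probability $C\exp(-q^{1/4})$,
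$$y_2(\text{output})\ge\rho^2\sum_{i=1}^Ny_2(X^i)-2q^{-1/4}.$$
Iterate this through $k$ steps. Except with probability $CN^k\exp(-q^{1/4})$, a sample $X$ from $\mu_n$ satisfies
$$y_2(X)\ge\rho^{2k}\sum_{i=1}^{N^k}y_2(\tilde X^i)-C\lambda^kq^{-1/4},$$
where the $\tilde X^i$ are independent with law $\mu_{n-k}$.

Both the last term and the mean of the first are $O(r^{1/32})=o(h^2)$. The variables $\sigma_2(\tilde X^i)$ are non-negative and have bounded second moments. Also $(N\rho^4)^k\le r^{1/56}$. The sub-Gaussian lower tail bound for sums of non-negative variables therefore gives
$$\mathbb P(y_2(X)<-h^2)\le\exp(-ch^4r^{-1/56})+CN^ke^{-q^{1/4}}\le\exp(-h^{-3}).$$
Thus $D_{h^2}(X)\le3h^2$ except with probability $2\exp(-h^{-3})$. Since $D_{h^2}(X)\le\tau+u_*$ always, Cauchy–Schwarz gives the claim. ∎

**Proposition 4.6 (The defect contracts).** *Let $a\in\{h,2h\}$, and let $a_i\in[0,2h]$ satisfy $\sum_{i=1}^Na_i\le a+Nh^2$. Let $Y=\mathrm{MC}(\kappa(x^1\sqcup\dots\sqcup x^N))$. For every fixed $t>0$, uniformly over the vectors $x^i$,*
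$$\mathbb E\exp\big(tD_a(Y)/h\big)\le(1+o(1))\exp\Big(tN^{-1/4}\sum_iD_{a_i}(x^i)/h\Big).$$

**Proof:** Let $z$ consist of all kept coordinates, multiplied by $\kappa$. Let $S$ be $\kappa$ times the total deleted mass. Let $Y^\circ=\mathrm{MC}(z)$ be obtained from the subgraph induced on the kept coordinates.

We have $s_{q/\kappa}(z)\le w:=w_*+\kappa^2(a+Nh^2)$. Now $(1-w)/\kappa=1/\rho+O(h)$ and $F(w)=u_*+\rho^2a+O(h^2)$. Lemma 4.3(a) thus gives
$$\mathbb Es_{(1+c)q}(Y^\circ)\le u_*+a-ch. \tag{4.2}$$
By Lemma 4.4, the cost $\tau$ of trimming $Y^\circ$ to $s_q\le u_*+a$ satisfies $\mathbb Ee^{cq\tau}\le r^{-C}$.

Let $S'$ be the total mass of the components of $Y^\circ$ that are adjacent to a deleted coordinate. Given $Y^\circ$, these adjacencies are independent and have probabilities at most $SY_i^\circ$. By Lemma 4.1 and (4.2), for $0\le\theta\le q$,
$$\mathbb Ee^{\theta(S+S')}\le e^{\theta S}\,\mathbb E\prod_i\big(1+SY_i^\circ(e^{\theta Y_i^\circ}-1)\big)\le e^{\theta S(\lambda+2h)}. \tag{4.3}$$

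Delete from $Y$ the components that contain a deleted coordinate, and also the trimmed components of $Y^\circ$. What remains has $s_q\le u_*+a$. Let $\mathcal B$ be the exceptional event of Lemma 4.3(b) for $z$. By the convexity of $F$,
$$D_a(Y)\le(1+q^{-1/2})(S+S'+\tau)+\rho^2\sum_i\big(u_*-\sigma_2(x^i_{\rm kept})\big)_++q^{-1/4}+u_*1_{\mathcal B}.$$
For every fixed $t'$, we have $\mathbb E\exp\big(t'(\tau+q^{-1/4}+1_{\mathcal B})/h\big)\to1$. The claim follows from (4.3) and Cauchy–Schwarz, because $\kappa\lambda=\rho<N^{-1/4}$. ∎

## 5. Proofs: Reduction to finitely many moments

### 5.1. Derivatives of the coalescent

**Lemma 5.1.** *If $\Phi\in\mathcal C$, then $P\Phi\in\mathcal C$. With $Y=\mathrm{MC}(x)$,*
$$|\nabla^jP\Phi|(x)\le\mathbb E\Big[(1+2\sigma_2(Y))^j\sup_{\tilde Y}|\nabla^j\Phi|(\tilde Y)+C_j(1+\sigma_2(Y))^j\max_{i<j}\sup_{\tilde Y}|\nabla^i\Phi|(\tilde Y)\Big].$$
*Here $\tilde Y$ ranges over the vectors obtained from $Y$ by redistributing mass among at most $2j$ coordinates.*

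**Proof:** Smoothness is clear, since $P\Phi$ is a finite sum over graphs. Mark vertices $i_1,\dots,i_j$, with repetitions allowed, and increase the mass of $i_l$ by $t_l$. We want the coefficient of $t_1\cdots t_j$ in the resulting value of $P\Phi$.

The graph for the increased masses is obtained from the graph for $x$ by adding independent edges of two kinds:

- from $i_l$ to each component $C$, of mass $Y_C$, with probability $1-e^{-t_lY_C}$;
- from $i_l$ to $i_{l'}$, for $l<l'$, with probability $1-e^{-t_lt_{l'}}$.

Given the original graph, the expectation is $\prod_e(1+p_e\Delta_e)$ applied to $\Phi$. Here $p_e$ is the probability of the edge $e$, and $\Delta_e$ is the change caused by adding it.

In the coefficient of $t_1\cdots t_j$, each index $l$ does exactly one of three things. It differentiates $\Phi$ in the mass of the component of $i_l$. Or it selects a component $C$ and contributes $Y_C\Delta_{(l,C)}$. Or it is paired with another index $l'$ and contributes $\Delta_{(l,l')}$.

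Call $l$ *free* if it selects a component that contains no marked vertex and is selected by no other index. Whatever the other edges do, $\Delta_{(l,C)}$ then moves the mass $Y_C$ from one coordinate to another. It is therefore an integral, over an interval of length $Y_C$, of a difference of two partial derivatives. After summing over $C$, a free index contributes one derivative and a factor at most $2\sigma_2(Y)$.

The terms in which every index differentiates or is free give the first part of the bound. In the other terms, bound the non-free differences by the triangle inequality. These terms contain fewer than $j$ derivatives. Their coefficients are products of masses of marked components and of sums $\sigma_k(Y)\le\sigma_2(Y)^{k/2}$ with $k\ge2$. This gives the second part.

Finally, if $j=1$ and $x_{i_1}=0$, every term vanishes. So $P\Phi\in\mathcal C$. ∎

### 5.2. Taylor expansion at dust

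For an integer $p\ge4$, a constant $B\ge1$ and $a\in\{h,2h\}$, put
$$W(x)=\exp(D_a(x)/h),\qquad \|\Phi\|=\max_{j\le p}\ \sup_x\frac{|\nabla^j\Phi|(x)}{B^jW(x)} .$$
By (4.1), each polynomial has norm bounded uniformly in $r$.

For $\pi=\{k_1,\dots,k_l\}$, define
$$\partial_\pi\Phi(x)=\partial_{b_1}^{k_1}\cdots\partial_{b_l}^{k_l}\Phi(x\sqcup b)\big|_{b=0}.$$
This function belongs to $\mathcal C$. The *jets* of $\Phi$ at $u$ are the limits of $\partial_\pi\Phi(e_u^\delta)$ as $\delta\to0$, including the case $\pi=\emptyset$.

There is a unique polynomial of degree at most $m$ with prescribed jets for $|\pi|\le m$. Indeed, for $Q=\hat Q(\sigma_2-u,\sigma_3,\dots)$, the jets are the derivatives at $b=0$ of $\hat Q(\sigma_2(b),\sigma_3(b),\dots)$. The products of the $\sigma_k$ form a basis for the span of the monomial symmetric functions with all exponents at least $2$.

**Lemma 5.2.** *Let $\Phi\in\mathcal C$.*

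*(a) Suppose that the derivatives of $\Phi$ of order at most $m+4$ are bounded on $\{\omega_u\le c\}$. Then its jets at $u$ exist for $|\pi|\le m$. If they vanish, then $|\nabla^j\Phi|(x)\le C\omega_u(x)^{(m-j)/4}$ for $j\le m$ and small $\omega_u(x)$.*

*(b) If $\|\Phi\|\le1$, its jets at $u_*$ exist for $|\pi|\le p-4$ and are bounded by $B^p$. If they vanish, then $|\nabla^j\Phi|(x)\le C_B(D_a(x)+h)W(x)$ for $j\le p-4$ and all $x$.*

**Proof:** Let $\Psi\in\mathcal C$ and $\omega_u(x)\le1$. We join $x$ to $e_u^\delta$ by the following path. Treat the coordinates of $x$ in turn. Shrink the current coordinate $b$ to zero, and then grow $\lfloor b^2/\delta^2\rfloor$ coordinates of size $\delta$, one after another. At the end, add or remove coordinates of size $\delta$ to reach $e^\delta_u$.

Let $H$ bound the derivatives of $\Psi$ of orders $2$, $3$ and $4$ along this path. Put $\Psi_2=\frac12\partial_{\{2\}}\Psi$. Since $\Psi$ and $\Psi_2$ belong to $\mathcal C$,
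$$\Psi(y\sqcup b)=\Psi(y)+b^2\Psi_2(y)+O(Hb^3),\qquad \Psi_2(y\sqcup\delta)=\Psi_2(y)+O(H\delta^2).$$
So replacing $b$ changes $\Psi$ by $O(Hb^3)$, up to an error that vanishes with $\delta$. The last stage changes it by $O(H|\sigma_2(x)-u|)$, up to a similar error. Hence
$$\limsup_{\delta\to0}|\Psi(x)-\Psi(e_u^\delta)|\le CH\omega_u(x). \tag{5.1}$$
For small $\delta$, the path satisfies $\omega_u\le3\omega_u(x)$ and $s_q\le\max(s_q(x),ue^{q\delta})$. Also, $\sigma_2$ stays above $\min(\sigma_2(x),u)-2\|x\|_\infty^2$. Taking $x=e_u^{\delta'}$ in (5.1) proves that the jets exist in both cases. Their bound in (b) holds because $W(e^\delta_{u_*})\to1$.

For (a), let $H_j(t)$ be the supremum of $|\nabla^j\Phi|$ on $\{\omega_u\le t\}$. To estimate a derivative of order $j\le m$, first shrink the differentiated coordinates to zero. The derivative then either vanishes or has the form $\partial_\pi\Phi$, to which (5.1) applies. Thus
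$$H_j(t)\le Ct\max_{1\le i\le4}H_{j+i}(Ct).$$
Downward induction on $j$ proves (a).

For (b), we may assume $D_a(x)\le1/2$. Shrink both the deleted and the differentiated coordinates to zero. This changes the derivative by at most $C_B(D_a(x)+h)W(x)$. The remaining vector has $\omega_{u_*}\le D_a(x)+3h$, and we apply (5.1) to it. Along both paths, the defect is at most $D_a(x)+O(q^{-1/2})$, so the weight is at most $2W(x)$. ∎

### 5.3. The map on moments

Let $Q$ be a polynomial of degree at most $M$. If $\omega_{w_*}(z)$ is small, Lemmas 4.1 and 4.3(a) bound all moments of $\sigma_2(\mathrm{MC}(z))$. By Lemma 5.1, each derivative of $PQ$ is bounded there. Let $P_0Q$ be the polynomial of degree at most $M$ with the same jets at $w_*$ as $PQ$.

The expectation of $P_0Q(\kappa(X^1\sqcup\dots\sqcup X^N))$ is a polynomial in $\mathbf m(\mu)$. Taking $Q=y_\pi$ for all $\pi$ defines a polynomial map $\mathbf m\mapsto\mathcal F(\mathbf m)$.

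We will also use the joint cumulants $c_\pi$ of the variables $y_k$. They are related to the moments by a polynomial change of coordinates, which is the identity to first order.

**Lemma 5.3.** *The map $\mathcal F$ first multiplies each $c_\pi$ by $N\rho^{|\pi|}$. It then runs, for time $1/\lambda$, the equations $\frac d{dt}\mathbb EQ=\mathbb E\mathcal GQ$, with each $\sigma_k$ replaced by $y_k$ and all moments of degree above $M$ set to zero.*

**Proof:** Run the coalescent from $b\sqcup e^\delta_{w_*}$, with $b$ small and fixed, and let $\delta\to0$. Reveal first the edges within $e^\delta_{w_*}$. By Lemma 4.3(b), the resulting components have $\sigma_2\to u_*$ and vanishing maximum.

The components adjacent to $b_i$ have total mass tending to $u_*b_i$. The numbers of components adjacent to both $b_i$ and $b_j$ tend to independent Poisson variables with means $u_*b_ib_j$. With probability tending to one, no component is adjacent to three of the $b_i$.

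So in the limit, the vertex $i$ has mass $\lambda b_i$, and $i,j$ are joined with probability $1-e^{-\lambda b_ib_j}$. The remaining components form dust of strength $u_*$. For $Q=\hat Q(y_2,y_3,\dots)$, this gives
$$PQ(b\sqcup e_{w_*}^\delta)\longrightarrow\mathbb E\,\hat Q(\sigma_2,\sigma_3,\dots)\big(\mathrm{MC}_{1/\lambda}(\lambda b)\big).$$
The bounds above justify taking expectations and derivatives in $b$. The Taylor series of the right side is $(e^{\mathcal G/\lambda}\hat Q)(\lambda b)$.

For $z=\kappa(x^1\sqcup\dots\sqcup x^N)$, we have $\sigma_2(z)-w_*=\kappa^2\sum_iy_2(x^i)$, and $\sigma_k(z)=\kappa^k\sum_iy_k(x^i)$ for $k\ge3$. Cumulants add over independent summands, and $\kappa\lambda=\rho$. The lemma follows. ∎

### 5.4. The main estimate

For laws $\mu$ and $\nu$, let $Z^i$ be the concatenation of $i-1$ samples from $\mu$ and $N-i$ samples from $\nu$, all independent. Define
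$$A_{\mu,\nu}\Phi(x)=\sum_{i=1}^N\mathbb E\,P\Phi\big(\kappa(x\sqcup Z^i)\big).$$
For a finitely supported signed measure $\eta$ of total mass zero, put $(\eta A)(\Phi)=\eta(A\Phi)$. Telescoping gives
$$\mathcal R\mu-\mathcal R\nu=(\mu-\nu)A_{\mu,\nu}.$$

Replacing $P$ by $P_0$ gives a matrix $\mathcal L_{\mu,\nu}$ acting on $\mathbf m(\eta)$. It is polynomial in $\mathbf m(\mu)$ and $\mathbf m(\nu)$. It equals $D\mathcal F(\mathbf m(\mu))$ when these two vectors agree, and it maps $\mathbf m(\mu-\nu)$ to $\mathcal F(\mathbf m(\mu))-\mathcal F(\mathbf m(\nu))$.

Choose $\theta_0<1$ exceeding $\kappa(2\lambda-1)$ by a fixed margin. Choose $p_0\ge4$ with $3N\theta_0^{p_0-3}\le1/4$. We write $\|\cdot\|$ for the norm with $(p,a)=(p_0,h)$, and $\|\cdot\|'$ for the norm with $(p,a)=(2p_0,2h)$. The same symbols denote the dual norms on signed measures. Thus $|\mathbf m(\eta)|\le C\|\eta\|'\le C'\|\eta\|$.

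Fix an integer $J\ge10$ and put $M=2p_0+1600J$. Only the expansion in Theorem 1.3 needs $J>10$.

**Proposition 5.4.** *There is $B$ such that the following hold for all small $r$ and all regular laws $\mu,\nu,\tilde\mu,\tilde\nu$. Write $A=A_{\mu,\nu}$.*

*(a) $\mathbf m(\mathcal R\mu)=\mathcal F(\mathbf m(\mu))+O(r^J)$.*

*(b) In either norm,*
$$\mathbf m(\eta A)=\mathcal L_{\mu,\nu}\mathbf m(\eta)+O(r^J\|\eta\|),\qquad \|\eta A\|\le\tfrac12\|\eta\|+C|\mathbf m(\eta A)|.$$

*(c) $\|\eta A-\eta A_{\tilde\mu,\tilde\nu}\|'\le C\big(\|\mu-\tilde\mu\|+\|\nu-\tilde\nu\|\big)\|\eta\|$.*

**Proof:** Fix $t>0$ with $(1+2t)N^{-1/4}\le1$. Let $z=\kappa(x\sqcup Z^i)$ and $Y=\mathrm{MC}(z)$. Regularity, Jensen's inequality and Proposition 4.6 give
$$\mathbb EW(Y)^{1+2t}\le2W(x). \tag{5.2}$$
By (4.1), for each fixed $j$ and all vectors,
$$(1+2\sigma_2)^j\le(2\lambda-1+o(1))^jW^t,\qquad (\omega_{u_*}+D_a+h)^j\le C_jh^jW^t. \tag{5.3}$$
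Also, $W(\tilde Y)\le(1+o(1))W(Y)$ for the vectors $\tilde Y$ of Lemma 5.1.

*The moment estimates.* By Lemmas 5.1 and 5.2(a), for $j\le2p_0$ and all $z$,
$$|\nabla^j(PQ-P_0Q)|(z)\le C\,\omega_{w_*}(z)^{400J}\,\mathbb E\big(1+\sigma_2(\mathrm{MC}(z))\big)^C .$$
When $\omega_{w_*}(z)$ is not small, this follows from Lemma 5.1 alone. Now $\omega_{w_*}(z)$ is at most the sum of $\omega_{u_*}$ over the $N$ blocks. By (5.2), (5.3), regularity and Cauchy–Schwarz, the expectation of the right side over $Z^i$ is at most
$$Ch^{400J}W(x)=Cr^JW(x).$$
This proves the first part of (b). Averaging over $x$ with $j=0$ proves (a).

*The contraction.* Let $\|\Phi\|\le1$. Write $\Phi=Q+\Psi$, where $Q$ has degree at most $p-4$ and the same jets at $u_*$ as $\Phi$. The coefficients of $Q$ are bounded, so $|(\eta A)(Q)|\le C|\mathbf m(\eta A)|$.

Derivatives of $Q$ of order above $p-4$ vanish. By Lemma 5.2(b) and (5.3),
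$$|\nabla^j\Psi|\le B^jW\quad(p-4<j\le p),\qquad |\nabla^j\Psi|\le C_BhW^{1+t}\quad(j\le p-4).$$
Insert these bounds in Lemma 5.1, and note that each derivative in $x$ brings a factor $\kappa$. With (5.2) and (5.3), we get
$$|\nabla^jA\Psi|(x)\le N\Big[\big(3\theta_0^jB^j+CB^{j-1}\big)1\{j>p-4\}+C_Bh\Big]W(x).$$
Here $C$ does not depend on $B$. Taking $B$ large, and then $r$ small, gives $\|A\Psi\|\le1/2$. This completes (b).

*Dependence on the laws.* Let $\|\Phi\|'\le1$, and consider $\mathbb EP\Phi(\kappa(x\sqcup\tilde x\sqcup Z))$, where $Z$ consists of $N-2$ independent regular blocks. Apply Lemma 5.1, and Proposition 4.6 with $a=2h$ and $a_1=a_2=h$. The derivatives of order at most $p_0$ in each of $x$ and $\tilde x$ are bounded by
$$C\exp\big((D_h(x)+D_h(\tilde x))/h\big).$$
Changing the laws one block at a time gives $\|(A-A_{\tilde\mu,\tilde\nu})\Phi\|\le C(\|\mu-\tilde\mu\|+\|\nu-\tilde\nu\|)$. This proves (c). ∎

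## 6. Proofs: Convergence to the fixed point

### 6.1. A normal form

By Lemma 5.3, $\mathcal F(0)=0$ and $\mathcal F$ is analytic in $\varepsilon$. It commutes with the symmetry $c_\pi\mapsto(-1)^{|\pi|}c_\pi$. The matrix $D\mathcal F(0)$ is triangular, with diagonal entries $N\rho^{|\pi|}$. These are $\lambda$ for $c_2$, then $N^{\varepsilon/2}$ for $c_3$, and at most $N\rho^4<1$ for all other cumulants. The $c_2$ and $c_3$ axes are eigendirections.

We can therefore solve, order by order, for a cubic curve $\Gamma(g)$ and a number $b=b(\varepsilon)$ such that $\Gamma(g)$ has $c_3=g$ and
$$\mathcal F(\Gamma(g))=\Gamma\big(N^{\varepsilon/2}g-bg^3\big)+O(g^4).$$
The equations are uniquely solvable because the eigenvalues other than $N^{\varepsilon/2}$ stay away from $1$. The symmetry excludes a quadratic term.

We compute $b(0)$. The operator $\mathcal G$ multiplies $\exp(\sum_k t_k\sigma_k)$ by an expression with at most two factors $\sigma$ in each term. Hence each term of $\dot c_\pi$ is a product of at most two cumulants, of total degree $|\pi|+2$. Direct calculation gives
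$$\begin{aligned}
\dot c_2&=c_2^2+c_{22}-c_4, & \dot c_3&=3c_2c_3+3c_{23}-3c_5,\\
\dot c_4&=4c_2c_4+3c_3^2+\cdots, & \dot c_{22}&=4c_2c_{22}+2c_3^2+\cdots,\\
\dot c_5&=5c_2c_5+10c_3c_4+\cdots,\qquad & \dot c_{23}&=5c_2c_{23}+3c_3c_{22}+6c_3c_4+\cdots,
\end{aligned} \tag{6.1}$$
where the dots are linear in cumulants of degree $6$ or $7$.

At $\varepsilon=0$, the scaling step multiplies $c_\pi$ by $\lambda^{3-|\pi|}$. Put $s_0=1/(\lambda(\lambda-1))$, and let time $s$ run from $s_0$ to $s_0+1/\lambda=\lambda s_0$. Up to $O(g^4)$, the solution compatible with the scaling step has zero cumulants of degree at least $6$, and
$$c_4=3g^2s,\quad c_{22}=2g^2s,\quad c_5=15g^3s^2,\quad c_{23}=12g^3s^2,\quad c_2=g^2\Big(a_0-\frac{s^2}2\Big), \tag{6.2}$$
where $(\lambda-1)a_0=(\lambda^3-1)s_0^2/2$. Then $\dot c_3=g^3(3a_0-\frac{21}2s^2)$. Integrating,
$$b(0)=2(\lambda^3-1)s_0^3=2(1-1/N)/u_*^3>0 .$$
The curve $\Gamma$ is given by (6.2) at $s=\lambda s_0=1/u_*$. Put
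$$g_*=\big((N^{\varepsilon/2}-1)/b\big)^{1/2}=G+O(\varepsilon^{3/2}).$$

Write $\mathbf m=\Gamma(g)+\xi\mathbf e+\zeta$. Here $\mathbf e$ is the unit vector on the $c_2$ axis, and $\zeta$ lies in the stable subspace of $D\mathcal F(0)$. In these coordinates, $\mathcal F$ reads
$$\xi'=\lambda\xi+\mathcal E_1,\qquad g'=N^{\varepsilon/2}g-bg^3+\mathcal E_2,\qquad \zeta'=S\zeta+\mathcal E_3. \tag{6.3}$$
The matrix $S$ has norm at most some $\theta<1$, in a suitable norm. The smooth function $\mathcal E$ vanishes to second order at the origin, and is $O(g^4)$ when $\xi=\zeta=0$. So, for $|\mathbf m|\le r$,
$$|\mathcal E|\le Cr(|\xi|+|\zeta|)+Cr^4,\qquad |\partial_g\mathcal E|\le C(r^3+|\xi|+|\zeta|),\qquad |\partial_{\xi,\zeta}\mathcal E|\le Cr .$$
Also, $\mathbb E\sigma_2-u_*=\xi+O(g^2+|\zeta|)$ and $\mathbb E\sigma_3=g+O(|\zeta|)$.

By Propositions 4.5 and 5.4(a), an orbit that has been $r$-small at $k(r)+1$ consecutive times obeys (6.3) at the next step, with an additional error $O(r^J)$.

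### 6.2. Trapped orbits

Fix a small $R_0>0$, independent of $\varepsilon$. For $2g_*\le R\le R_0$, with $R>0$, define
$$\mathcal T(R)=\big\{|\xi|\le R,\ \ |g|\le R+|\xi|,\ \ |\zeta|\le R^3+R^{1/2}|\xi|\big\}.$$
Choose $C_*$ so that $|\mathbf m|\le C_*R$ on $\mathcal T(R)$.

**Lemma 6.1.** *Suppose that an orbit lies in $\mathcal T(R)$ at $k(C_*R)+1$ consecutive times. From the last of these times on, one of the following happens.*

*(i) It stays in $\mathcal T(R)$ forever, with $|\xi|<R/4$. We call it* trapped.

*(ii) It first leaves $\mathcal T(R)$ with $\xi>R$ or with $\xi<-R$. We say that it* exits upward *or* downward.

*Up to and including the exit time, $\mathbb E\sigma_2-u_*=\xi+O(R^{3/2})$. Each type of exit is an open condition in a continuous family of such orbits.*

**Proof:** In $\mathcal T(R)$, the errors in (6.3) are at most $CR|\xi|+CR^4$. Hence $|\xi'|\ge(\lambda-CR)|\xi|-CR^4$. Moreover, once $|\xi|\ge R/4$, it grows geometrically and keeps its sign.

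The function $N^{\varepsilon/2}g-bg^3$ is odd and increasing on $[-2R,2R]$. On $[R,2R]$ it is at most $g-\frac34bR^3$. Therefore
$$|g'|\le R+(1+CR)|\xi|-\tfrac34bR^3+CR^4\le R+|\xi'|,$$
$$|\zeta'|\le\theta R^3+(\theta R^{1/2}+CR)|\xi|+CR^4\le R^3+R^{1/2}|\xi'|.$$
So only the constraint on $\xi$ can fail. Openness follows by looking at the first time at which $|\xi|>R/2$. ∎

**Lemma 6.2.** *Consider an orbit trapped in $\mathcal T(R_0)$. If $\varepsilon=0$, then $\mathbf m(\mu_n)\to0$. If $\varepsilon>0$ is small, then for all large $n$,*
$$g_n=g_*+O(\varepsilon),\qquad |\xi_n|+|\zeta_n|=O(\varepsilon^2).$$

**Proof:** Let $\bar r=\limsup|\mathbf m(\mu_n)|$. If $\varepsilon>0$, then $\bar r>0$. Otherwise, Lemma 4.2(c) would make the positive sequence $\mu_n(\sigma_3)$ eventually increase.

Suppose that $\bar r>0$, and work at level $2\bar r$. Solving (6.3) backward for $\xi$ and forward for $\zeta$ gives $\limsup(|\xi_n|+|\zeta_n|)\le C\bar r^4$. Thus $\bar g=\limsup|g_n|\asymp\bar r$, and for large $n$,
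$$g_{n+1}=N^{\varepsilon/2}g_n-bg_n^3+O(\bar g^4).$$
It follows that $b\bar g^2\le N^{\varepsilon/2}-1+C\bar g^3$. This is impossible for $\varepsilon=0$. For $\varepsilon>0$, it gives $\bar g\le g_*+C\varepsilon$.

Since $\mu_n(\sigma_3)>0$, we have $g_n\ge-C\bar g^4$. So $g_n\ge\bar g/2$ infinitely often. On the interval $[\bar g/2,\,g_*-C_1\varepsilon]$, the increments of $g_n$ are bounded below by a positive number, provided that $C_1$ is large. Hence $g_n$ eventually reaches $g_*-C_1\varepsilon$ and stays above it. ∎

From now on, when $\varepsilon>0$, the norms are taken at the level $r=2C_*g_*\asymp\sqrt\varepsilon$.

**Proposition 6.3.** *For small $\varepsilon>0$, any two trapped orbits satisfy $\|\mu_n-\nu_n\|\le C'N^{-\varepsilon n/2}$, with $C'$ depending on $\varepsilon$ and on the orbits.*

**Proof:** For large $n$, both laws are regular. Let $\hat\xi,\hat g,\hat\zeta$ be the absolute differences of their coordinates, and let $\Delta=\|\mu_n-\nu_n\|$. Primes denote the next time.

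By Lemma 6.2, $N^{\varepsilon/2}-3bg^2=1-\varepsilon\log N+O(r^3)$ between the two orbits. Proposition 5.4(b) and (6.3) give
$$\begin{aligned}
\hat\xi'&\ge\lambda\hat\xi-Cr(\hat\xi+\hat\zeta)-Cr^3\hat g-r^9\Delta,\\
\hat\zeta'&\le\theta\hat\zeta+Cr(\hat\xi+\hat\zeta)+Cr^3\hat g+r^9\Delta,\\
\hat g'&\le(1-\varepsilon\log N+Cr^3)\hat g+Cr(\hat\xi+\hat\zeta)+r^9\Delta,\\
\Delta'&\le\tfrac23\Delta+C(\hat\xi+\hat\zeta+\hat g).
\end{aligned} \tag{6.4}$$
Put $U=\hat\zeta+r^2\hat g+r^5\Delta$ and $V=\hat\zeta+\hat g+r^3\Delta$. Then
$$\hat\xi'\ge(\lambda-Cr)\hat\xi-CrU,\qquad U'\le(1+Cr)U+Cr\hat\xi .$$
This gives a dichotomy:

- If $\hat\xi>U$, the same holds at the next step, and $\hat\xi'\ge(\lambda-Cr)\hat\xi$.
- If $\hat\xi\le U$, then substitution in (6.4) gives $V'\le N^{-\varepsilon/2}V$.

The first case cannot occur, since $\hat\xi$ is bounded. So $V$ decays at the stated rate. ∎

### 6.3. Completing the proofs of Theorems 1.1 and 1.2

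**Proof of Theorem 1.1:** We first show that the critical orbit is trapped. Put $R=R_0$ and $k=k(C_*R)$.

Start with $\varepsilon=0$, and let $\beta_0$ be the critical point in that case. By (Q2), $u_n(\beta_0)\asymp1$ and $\mu_n^{\beta_0}(\sigma_3)\to0$. Lemma 4.2(c) shows that the bounded sequence $1/u_n$ satisfies $1/u_{n+1}=\lambda/u_n-1+o(1)$. Hence $u_n(\beta_0)\to u_*$. Lemmas 4.1 and 4.2(a) then give $\mathbf m(\mu_n^{\beta_0})\to0$.

Choose $n_0$ such that this orbit lies in the interior of $\mathcal T(R)$, with $|u_n-u_*|<R/2$, for all $n\ge n_0$. By continuity, there are $\beta^-<\beta_0<\beta^+$ such that the orbits lie in $\mathcal T(R)$ at times $n_0,\dots,n_0+k$, for all $\beta\in[\beta^-,\beta^+]$ and all small $\varepsilon\ge0$.

By (1.1), $u_n(\beta)/\beta$ is non-decreasing in $\beta$. So at $\varepsilon=0$, neither $u_n(\beta^+)$ nor $u_n(\beta^-)$ tends to $u_*$. By Lemma 6.2, both of these orbits exit. By monotonicity, $\beta^+$ exits upward and $\beta^-$ exits downward. By openness, the same holds for all small $\varepsilon>0$. For each such $\varepsilon$, connectedness then gives a trapped value $\beta^*\in[\beta^-,\beta^+]$.

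By (1.1), $\chi(\beta^*)=\infty$, so $\beta_c\le\beta^*$ by (Q5). On the other hand, Lemma 4.2(b) gives
$$\frac1{u_{n+j}}-\frac1{u_*}\ge\lambda^j\Big(\frac1{u_n}-\frac1{u_*}\Big). \tag{6.5}$$
So a downward exit implies $\chi(\beta)<\infty$. As such exits form an open set, they imply $\beta<\beta_c$. Thus $\beta_c\in[\beta^-,\beta^*]$, and its orbit does not exit downward. It does not exit upward either, because $u_n(\beta_c)\le u_n(\beta^*)\le u_*+R/2$ for $n\ge n_0+k$. Hence it is trapped.

Apply Proposition 6.3 to $\mu_n=\mu_n^{\beta_c}$ and $\nu_n=\mu_{n+1}^{\beta_c}$. It follows that $\mu_n(\Phi)$ converges at rate $N^{-\varepsilon n/2}$ for every $\Phi$ of finite norm. This includes all polynomials. It also includes the functions
$$\exp\Big(-t\sigma_2(x)-\sum_if(x_i)\Big),\qquad t\ge0,\quad 0\le f\in C_c^\infty(0,\infty). \tag{6.6}$$
These functions determine a law on $\ell^2_\downarrow$. Together with (Q3), this proves convergence in each $\ell^s_\downarrow$ to a law $\mu_*$ with no atom at zero. By (Q4), $\mathcal R\mu_*=\mu_*$.

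Since all moments are bounded, the limit of $\mu_n(Q)$ is $\mu_*(Q)$, which proves (a). Part (b) follows from Lemma 6.2 and (6.2). ∎

**Proof of Theorem 1.2:** Keep $R$ and $k$ as above, and let $f(u)=u/(\lambda-u)$. Vary $t$ so that $u=\mathbb E\sigma_2(tZ)$ runs from $f^{-k}(u_*-3R/4)$ to $f^{-k}(u_*+3R/4)$. Then $\mathbb E\sigma_3(tZ)\le C\sqrt{\eta_0}$.

Let $\eta_0\to0$. By Lemmas 4.1 and 4.2, the moments at each time $j\le k$ converge uniformly to those of dust of strength $f^j(u)$. With $a=f^j(u)-u_*$, that dust has $\xi=a+O(a^2)$ and $|g|+|\zeta|=O(a^2)$.

So, for small $\eta_0$, all these orbits lie in $\mathcal T(R)$ at times $0,\dots,k$. The two extreme ones have $\xi<-R/2$ and $\xi>R/2$ at time $k$. By Lemma 6.1, some $t$ gives a trapped orbit.

By Proposition 6.3, the expectations of (6.6) along this orbit converge to those under $\mu_*$. Thus the coordinates and the $\ell^2$ norm converge jointly in distribution to those of a sample from $\mu_*$. This is convergence in $\ell^2_\downarrow$. ∎

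## 7. Proofs: The susceptibility exponent

Fix a small $\varepsilon>0$, and take $R=2g_*$. The relation $\asymp$ may now depend on $\varepsilon$.

By Lemma 6.2, the critical orbit eventually lies in the interior of $\mathcal T(R)$. For $\beta<\beta_c$ close to $\beta_c$, Lemma 6.1 therefore applies from a fixed time on. By (Q5) and monotonicity, the orbit exits downward, at a time $n(\beta)$ that tends to infinity as $\beta\uparrow\beta_c$. By (1.1) and (6.5),
$$\chi(\beta)\asymp\lambda^{n(\beta)}. \tag{7.1}$$
It remains to find $n(\beta)$.

### 7.1. An expanding cone

Put $\delta_n=\mu_n^{\beta_c}-\mu_n^\beta$. Then $\delta_{n+1}=\delta_nA_n$, where $A_n=A_{\mu_n^{\beta_c},\mu_n^\beta}$.

Decompose $\mathbf m(\eta)=\varphi(\eta)\mathbf e+\mathbf m^\perp(\eta)$, where $\mathbf m^\perp$ lies in the sum of the neutral and stable subspaces of $D\mathcal F(0)$. Give this sum the norm $|g|+|\zeta|$, and put
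$$[\eta]=|\mathbf m^\perp(\eta)|+r\|\eta\|.$$
Since $\mathcal L=D\mathcal F(0)+O(r)$, Proposition 5.4(b) gives, for all large $n<n(\beta)$,
$$|\varphi(\eta A_n)-\lambda\varphi(\eta)|\le Cr\big(|\varphi(\eta)|+[\eta]\big),\qquad [\eta A_n]\le(1+Cr)[\eta]+Cr|\varphi(\eta)|. \tag{7.2}$$
The same holds for $[\eta]'$, defined with $\|\cdot\|'$. In particular, the cone $\{[\eta]\le|\varphi(\eta)|\}$ is invariant. Outside it, $[\eta]$ grows by a factor at most $1+Cr$ per step.

**Lemma 7.1.** *There is a fixed time $n_1$ such that, for $\beta<\beta_c$ close to $\beta_c$, the measure $\delta_{n_1}$ lies in the cone and $|\varphi(\delta_{n_1})|\asymp\beta_c-\beta$.*

**Proof:** At each fixed time, $\|\delta_n\|=O(\beta_c-\beta)$. Indeed, there are finitely many configurations, and their masses and probabilities are smooth in $\beta$. By (1.1), for all $n$,
$$\delta_n(\sigma_2)\ge(1-\beta/\beta_c)\,u_n(\beta_c)\ge c(\beta_c-\beta). \tag{7.3}$$

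On any fixed window of large times, (6.4) applies to the two orbits once $\beta$ is close enough to $\beta_c$. While $\hat\xi\le U$, the quantity $V$ decays geometrically. By (7.3), this can last only for a bounded time.

After that time, $\hat\xi$ grows by a factor at least $\lambda-Cr$ per step, and $[\delta_n]\le C_\varepsilon\hat\xi$. Outside the cone, $\hat\xi\le C[\delta_n]$, and $[\delta_n]$ grows by a factor at most $1+Cr$. So $\delta_n$ enters the cone after a further bounded time. In the cone, (7.3) gives the lower bound on $|\varphi(\delta_n)|$. ∎

### 7.2. Completing the proof of Theorem 1.3

For $n_1\le n<n(\beta)$, put
$$\eta_n=\frac{\delta_n}{\varphi(\delta_n)},\qquad \Lambda_n=\varphi(\eta_nA_n)=\lambda+O(r).$$
Then $\|\eta_n\|\le1/r$, and $|\varphi(\delta_n)|$ increases geometrically. Also $|\varphi(\delta_{n(\beta)})|\asymp1$.

By (7.2), the map $\eta\mapsto\eta A_n/\varphi(\eta A_n)$ contracts $[\cdot]'$ on the part of the cone where $\varphi=1$. The contraction factor is $1/\lambda+O(r)<1$.

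Compare the pairs $(\beta,n)$ and $(\tilde\beta,\tilde n)$, going back $\lfloor(n\wedge\tilde n-n_1)/2\rfloor$ steps in each. Proposition 5.4(c) bounds the effect of using different operators. Proposition 6.3 bounds the distance between the critical laws at different times, and $\|\delta_n\|\le|\varphi(\delta_n)|/r$. For some $\theta_1=\theta_1(\varepsilon)<1$, we obtain
$$[\eta_n-\tilde\eta_{\tilde n}]'+|\Lambda_n-\tilde\Lambda_{\tilde n}|\le C_\varepsilon\Big(\theta_1^{\,n\wedge\tilde n}+|\varphi(\delta_n)|+|\varphi(\tilde\delta_{\tilde n})|\Big).$$
Hence $\Lambda_n$ and $\mathbf m(\eta_n)$ have limits $\Lambda$ and $\mathbf v$ as $n\to\infty$ and $\varphi(\delta_n)\to0$. Moreover,
$$|\Lambda_n-\Lambda|\le C_\varepsilon\big(\theta_1^n+|\varphi(\delta_n)|\big).$$
These errors have a bounded sum over $n<n(\beta)$. By Lemma 7.1, $\Lambda^{n(\beta)}(\beta_c-\beta)\asymp1$. Together with (7.1), this proves the power law, with
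$$\gamma=\frac{\log\lambda}{\log\Lambda}.$$

We now expand $\Lambda$. Passing to the limit in Proposition 5.4, and writing $\mathbf m_*=\mathbf m(\mu_*)$,
$$\mathcal F(\mathbf m_*)=\mathbf m_*+O(r^J),\qquad D\mathcal F(\mathbf m_*)\mathbf v=\Lambda\mathbf v+O(r^{J-1}). \tag{7.4}$$

In the equation $\mathcal F(\mathbf m)=\mathbf m$, solve for the non-neutral coordinates by the implicit function theorem, using the linear neutral coordinate $g$ as parameter. By the symmetry, the remaining equation has the form
$$g\big(N^{\varepsilon/2}-1-bg^2+O(g^4)\big)=0,$$
where the bracket is analytic in $(g^2,\varepsilon)$. So $\mathcal F$ has a fixed point $\mathbf p$ with $g=g_*+O(\varepsilon^{3/2})$, and with $g^2$ analytic in $\varepsilon$.

The left side of the last equation has derivative of order $\varepsilon$ near $g_*$. So Lemma 6.2 and (7.4) give $\mathbf m_*=\mathbf p+O(r^{J-2})$. The simple eigenvalue of $D\mathcal F(\mathbf p)$ near $\lambda$ is even in $g$, and hence analytic in $\varepsilon$. By (7.4), it differs from $\Lambda$ by $O(r^{J-2})$. The exponent $\gamma$ does not depend on $J$, and $J$ is arbitrary. This proves the expansion to all orders.

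Finally, linearize (6.1) along (6.2), and denote the perturbations by tildes. To leading order, the eigenvector with eigenvalue near $\lambda$ is
$$\tilde c_2=1,\qquad \tilde c_3=3gs,\qquad \tilde c_4=15g^2s^2,\qquad \tilde c_{22}=10g^2s^2 .$$
During the flow, $\tilde c_2$ then changes at rate $2c_2+\tilde c_{22}-\tilde c_4=g^2(2a_0-6s^2)$. The integral of this rate is
$$-(\lambda^3-1)s_0^3\,g^2=-\tfrac12b(0)g^2.$$
At $\mathbf p$, we have $bg^2=\frac12\varepsilon\log N+O(\varepsilon^2)$. Hence
$$\log\Lambda=\log\lambda-\tfrac14\varepsilon\log N+O(\varepsilon^2).$$
Since $\log\lambda=\frac13(1+\varepsilon)\log N$, this gives $\gamma=1+\frac34\varepsilon+O(\varepsilon^2)$. ∎

## 8. Open problems

Our value of $\varepsilon_0$ is not explicit, because (Q2) and continuity are used to bring the critical orbit near dust. Smallness is also needed to identify the neutral direction and to show that it contracts at the new fixed point.

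**Problem 8.1.** Prove the convergence in Theorem 1.1 for every $L\ge2$ and every $\alpha\in(d/3,d)$.

Theorem 1.2 concerns weakly coupled initial laws only.

**Problem 8.2.** For small $\varepsilon$, is $\mu_*$ the only non-zero fixed point of $\mathcal R$ that is a limit of percolation laws?

**Problem 8.3.** Is the series in Theorem 1.3 Borel summable to $\gamma$?
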